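\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tam}{tam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\HF}{H}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
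\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hR}{\widehat{\mathcal{R}}}
\newcommand{\hP}{\widehat{P}}
\newcommand{\ideal}[1]{\mathfrak{#1}}
\newcommand{\MF}{\mathsf{M}}
\newcommand{\CF}{\mathsf{S}}
\newcommand{\To}{\longrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\FL}{\mathrm{FL}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\mult}{\mathrm{m}}
\newcommand{\unr}{\mathrm{u}}
\newcommand{\Frob}{\mathrm{Frob}}

\begin{document}

\title[Adjoint motives at Eisenstein primes]{On the Tamagawa Number
Conjecture for Adjoint Motives at Eisenstein Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Extending a theorem of Fred Diamond, Matthias Flach and Li Guo, we prove
the $\lambda$-part of the Tamagawa number conjecture for the adjoint motive
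of a newform of weight $k\geq2$ and level $N$ at every prime
$\lambda\nmid Nk!$ for which the residual Galois representation is
reducible.
\end{abstract}
\maketitle

\section*{Introduction}

The Tamagawa number conjecture of S.~Bloch and K.~Kato \cite{BK} expresses
the special values of the $L$-function of a motive through periods, local
factors and orders of Galois cohomology groups. For the adjoint motive $A$
of a newform $f$ the values at $0$ and $1$ are critical. H.~Hida \cite{Hi}
related $L(A,1)$ to congruences between $f$ and other cusp forms, and
A.~Wiles, together with R.~Taylor, showed in many cases that these
congruences are counted by a Selmer group \cite{Wi,TW}.

F.~Diamond, M.~Flach and L.~Guo \cite{DFG} developed this into a proof of
the $\lambda$-part of the conjecture for every newform of weight $k\geq2$
and level $N$. They require that $\lambda\nmid Nk!$ and that the residual
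representation be absolutely irreducible over the quadratic subfield of
$\Q(\mu_p)$, where $p$ is the prime below $\lambda$. The second condition
excludes the \emph{Eisenstein primes} of $f$, at which the residual
representation is reducible.

J.~Newton and J.~Thorne \cite{NT} have since proved the finiteness of the
Selmer group without residual hypotheses, but their method does not give its
order. C.~Khare and S.~Patrikis \cite{KP} obtain explicit upper bounds under
the Taylor-Wiles hypothesis. They also report on work in progress by
Diamond, Iyengar, Khare and Manning on exact formulas beyond the setting of
\cite{DFG}, which we have not seen.

The present article settles the Eisenstein case. Let $\cO$ be the valuation
ring of a sufficiently large $\lambda$-adic coefficient field $E$. Choose a
finite set of primes $\Sigma$, with $p\notin\Sigma$, that contains the
divisors of $N$ and at least one odd prime. Removing the Euler factors at
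$\Sigma$ from $f$ gives an eigenform $g$ of a certain level $N_\Sigma$. We
write $\eta$ for the valuation of its congruence ideal in the cuspidal Hecke
algebra of $\Gamma_1(N_\Sigma)$, and $\HF^1_\Sigma$ for the Bloch-Kato
Selmer group without conditions at $\Sigma$. If $\lambda\nmid Nk!$ is an
Eisenstein prime, then up to scalars there is a unique Galois-stable lattice
$\Lambda_0$ whose reduction has no nonzero quotient that is unramified at
$p$.

\begin{thm}[see Theorem~\ref{thm:main}]\label{thm:intro}
Let $f$ be a newform of weight $k\geq2$, level $N$ and arbitrary character,
and let $\lambda\nmid Nk!$ be an Eisenstein prime of $f$.
\begin{description}
\item[(i) Tamagawa number conjecture] The $\lambda$-part of the conjecture
of Bloch and Kato holds for $L(A,0)$ and for $L(A,1)$.
\item[(ii) Congruence formula] The $\cO$-module
$\HF^1_\Sigma(\End\Lambda_0\otimes E/\cO)$ has length $\eta$.
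\end{description}
\end{thm}

Together with \cite{DFG} this proves the conjecture at all primes not
dividing $N\,k!\,(2k-1)(2k-3)$, a number that depends only on the level and
the weight. For an elliptic curve over $\Q$, part (i) applies to each odd
prime of good reduction that is the degree of a rational isogeny.

Integral comparisons of deformation rings and Hecke algebras at Eisenstein
primes were obtained by C.~Skinner and A.~Wiles \cite{SW1}, F.~Calegari and
M.~Emerton \cite{CE}, T.~Berger and K.~Klosin \cite{BKl}, and P.~Wake and
C.~Wang-Erickson \cite{WW1,WW2}, under restrictions on the level or on
certain class groups. Where the rings are complete intersections, Wiles'
numerical criterion leads to formulas similar to (ii). We impose no such
restrictions. Our Hecke algebras need not be Gorenstein, and the cohomology
of the modular curve need not be free over them.

The proof compares two descriptions of the dualising module of the cuspidal
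Hecke algebra $T$. On the Galois side we deform the \emph{split} residual
representation. The resulting ring is graded, as in the work of
J.~Bella\"{\i}che and G.~Chenevier \cite{BC} and of C.~Wang-Erickson
\cite{WE}, and its part of degree $0$ is finite over $\cO$ by a theorem of
L.~Pan \cite{Pa}. We count generators and relations degree by degree and
deduce that the module $C$ spanned by the lower left matrix entries is
dualising for $T$. A residue calculation then gives the order of the Selmer
group.

On the geometric side, the $p$-unramified part of the cuspidal cohomology is
a second dualising module, which contains $C$. The two therefore differ by a
single element $x\in T$. Using the cohomology of the open modular curve, as
M.~Ohta \cite{Oh} does in his study of Eisenstein congruences, we show that
$x$ becomes invertible in the normalisation of $T$, so that it is invertible
in $T$. This way of removing a discrepancy is taken from M.~Witte's proof
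\cite{Wit}, \S7, of the equivariant main conjecture of D.~Burns and
C.~Greither.

We do not treat the primes dividing $Nk!$, nor the irreducible residual
representations that are induced from the quadratic subfield of $\Q(\mu_p)$.

Section~\ref{sec:residues} contains the commutative algebra, and
Section~\ref{sec:FL} the facts from integral $p$-adic Hodge theory that we
need. In Section~\ref{sec:TNC} we recall the conjecture and bring it into a
convenient form. The deformation ring is presented in Section~\ref{sec:def}
and compared with the Hecke algebra in Section~\ref{sec:Hecke}.
Sections~\ref{sec:cohomology} and~\ref{sec:periods} determine the lattices
in cohomology and their periods. The results are assembled in the last
section.

\section{Residues on Graded Rings}\label{sec:residues}

In the whole article $p$ is an odd prime and $\cO$ is the valuation ring of
a finite extension $E$ of $\Q_p$, with uniformiser $\varpi$ and residue
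field $\FF$. The valuation $v$ is normalised by $v(\varpi)=1$. For an
$\cO$-module $X$ we write $\len X$ for its length and put
$X^*=\Hom_\cO(X,\cO)$.

This section combines R.~Stanley's description of the local cohomology of
torus covariants \cite{St} with the argument that J.~Tate gave for finite
complete intersections (\cite{MR}, Appendix).

Fix integers $r,m\geq0$ and $n\geq1$ and put $s=r+m+n$. In
$$
\hP=\cO[\![t_1,\dots,t_r,b_0,\dots,b_m,c_1,\dots,c_n]\!]
$$
we give the $t_i$ degree $0$, the $b_i$ degree $1$ and the $c_i$ degree
$-1$. Let $P_j$ consist of the power series all of whose monomials have
degree $j$, and let $P=\bigoplus_jP_j$. Then $P_0$ is the completion of the
degree $0$ part of the polynomial ring at $\ideal{n}=(\varpi,t_i,b_ic_j)$,
and $P$ is obtained from the polynomial ring by base change to $P_0$. Hence
$P$ is noetherian. Consider the ideals
$$
\ideal{b}=(\varpi,t_i,b_i),\qquad \ideal{c}=(\varpi,t_i,c_i),\qquad
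\ideal{M}=\ideal{b}+\ideal{c}
$$
of $P$. The radical of $\ideal{n}P$ is $\ideal{b}\cap\ideal{c}$.

For each of these three ideals, the local cohomology of $P$ agrees with that
of the polynomial ring. It vanishes except at the index given by the number
of generators. There it is a direct sum of copies of $E/\cO$, indexed by the
Laurent monomials in which precisely the variables of the ideal have
negative exponents. In particular,
\begin{equation}\label{eq:ranges}
\HF^{r+m+2}_{\ideal{b}}(P)_j=0\ \text{ for }j\geq-m,\qquad
\HF^{r+n+1}_{\ideal{c}}(P)_j=0\ \text{ for }j\leq n-1.
\end{equation}
Put $\mathcal{E}=\HF^{s+2}_{\ideal{M}}(P)$. Let $\kappa:\mathcal{E}\To E/\cO$
be the coefficient of the inverse of the product of all variables. This
monomial has degree $n-m-1$.

\begin{defn}
A \emph{finite system} is a sequence $u=(u_1,\dots,u_s)$ of homogeneous
elements of $\ideal{M}$ such that $(P/uP)_0$ is a finitely generated
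$\cO$-module. An entry may be zero, with any assigned degree. We put
$$
\delta(u)=\sum_i\deg u_i+n-m-1.
$$
The system is \emph{balanced} if $r$ entries have degree $0$, $m$ have
degree $1$ and $n$ have degree $-1$. In this case $\delta(u)=-1$.
\end{defn}

Let $K$ be the graded Koszul complex of a finite system $u$, with terms
$K^{-s},\dots,K^0=P$. Each $\HF^i(K)_j$ is finitely generated over
$(P/uP)_0$. On such modules, local cohomology at $\ideal{n}$ is local
cohomology at $\varpi$. We get exact sequences
\begin{equation}\label{eq:twocolumns}
0\To\HF^{i-1}(K)\otimes E/\cO\To\HF^i_{\ideal{n}}(K)\To\HF^i(K)_\tors\To0,
\end{equation}
and in particular $\HF^1_{\ideal{n}}(K)=(P/uP)\otimes E/\cO$. Moreover,
$\HF^i_{\ideal{M}}(K)=0$ for $i<2$, and $\HF^2_{\ideal{M}}(K)$ is a
submodule of $K^{-s}\otimes_P\mathcal{E}\cong\mathcal{E}$. The
Mayer-Vietoris sequence
\begin{equation}\label{eq:MV}
\HF^i_{\ideal{b}}(K)\oplus\HF^i_{\ideal{c}}(K)\To\HF^i_{\ideal{n}}(K)
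\To\HF^{i+1}_{\ideal{M}}(K)
\end{equation}
thus yields, for $i=1$, a $P$-linear map
$\partial_u:(P/uP)\otimes E/\cO\To\mathcal{E}$ that lowers degrees by
$\sum\deg u_i$.

\begin{defn}
The \emph{residue} $\res_u:(P/uP)_{\delta(u)}\To\cO$ is defined by
$\kappa(\partial_u(y\otimes z))=\res_u(y)z$ for all $z\in E/\cO$.
\end{defn}

\begin{lem}\label{lem:transformation}
Let $u$ and $u'$ be finite systems with $u_i=\sum_jz_{ij}u'_j$, where
$z_{ij}$ is homogeneous of degree $\deg u_i-\deg u'_j$. Put $Z=(z_{ij})$.
Then $\res_{u'}(y)=\res_u(y\det Z)$ for all $y\in P_{\delta(u')}$.
\end{lem}
\begin{proof}
The exterior powers of $Z$ map the Koszul complex of $u$ to that of $u'$.
This map is the identity on $K^0$ and multiplication by $\det Z$ on
$K^{-s}$. Now use the naturality of \eqref{eq:MV}.
\end{proof}

\begin{prop}\label{prop:duality}
Let $u$ be a balanced finite system, $R=(P/uP)_0$ and $C=(P/uP)_{-1}$. Then
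$R$ and $C$ are free over $\cO$, and $\res_u$ generates the $R$-module
$C^*$.
\end{prop}
\begin{proof}
Consider a basis element of $K$ that involves $e_0$, $e_+$ and $e_-$ entries
of $u$ of degree $0$, $1$ and $-1$. For a graded module $X$ it contributes
the summand $X_{j-e_++e_-}$ to $(K^{-e}\otimes_P X)_j$, where
$e=e_0+e_++e_-$. We apply this to the two modules in \eqref{eq:ranges}.

For $j=0$ the first module contributes nothing. The second contributes only
if $e_+=0$ and $e_-=n$, so that $e\leq r+n$. Hence
$\HF^i_{\ideal{b}}(K)_0$ and $\HF^i_{\ideal{c}}(K)_0$ vanish for $i\leq0$.
For $j=-1$ the second module contributes nothing. The first contributes only
if $e_+=m$ and $e_-=0$, so that $e\leq r+m$. Hence
$\HF^i_{\ideal{b}}(K)_{-1}$ and $\HF^i_{\ideal{c}}(K)_{-1}$ vanish for
$i\leq1$.

By \eqref{eq:MV} and \eqref{eq:twocolumns} with $i=0$, the modules $R$ and
$C$ are torsion-free. By \eqref{eq:MV} with $i=1$, the map $\partial_u$ is
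injective on $C\otimes E/\cO$. An element $y\in\mathcal{E}_{n-m-1}$ with
$\kappa(P_0y)=0$ is zero. So $R\res_u$ has trivial annihilator in
$C\otimes E/\cO$, which is the Pontryagin dual of $C^*$. Therefore
$R\res_u=C^*$.
\end{proof}

In this situation put $T=R/\Ann_RC$. Then $T\cong C^*$ is free over $\cO$,
and the residue gives an isomorphism of $T$-modules
\begin{equation}\label{eq:Cdual}
C\cong T^*,\qquad y\mapsto(a\mapsto\res_u(ay)).
\end{equation}
Assume that $T$ is reduced. Let $\theta:\hP/u\hP\To\cO$ be a local
homomorphism of $\cO$-algebras, with kernel $\ideal{p}$, for which
\begin{equation}\label{eq:betagamma}
\beta=\min_iv(\theta(b_i)),\qquad\gamma=\min_iv(\theta(c_i))
\end{equation}
are finite. As $\theta(C)\neq0$, the restriction of $\theta$ to $R$ factors
through $T$. Let $e_\theta\in T\otimes E$ be the corresponding idempotent,
and let $\eta$ be the valuation of the congruence ideal
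$\theta(T\cap Ee_\theta)$. Since $e_\theta T^*$ is dual to
$T\cap Ee_\theta$, we have
\begin{equation}\label{eq:eta}
e_\theta T^*=\varpi^{-\eta}\cO\theta.
\end{equation}

\begin{prop}\label{prop:cotangent}
The $\cO$-module $\ideal{p}/\ideal{p}^2$ has rank $1$, and its torsion
submodule has length $\eta+\gamma+\min(\beta,\gamma)$.
\end{prop}
\begin{proof}
After translating the $t_i$ and making linear changes of the $b_i$ and of
the $c_i$, we may assume that $\theta$ kills all variables except $b_0$ and
$c_1$. Consider
$$
u'=(t_1,\dots,t_r,\ b_1,\dots,b_m,\ c_2,\dots,c_n,\ b_0c_1-\theta(b_0c_1)).
$$
Each graded piece of $P/u'P$ is free of rank $1$ over $\cO$, generated by a
power of $b_0$ or of $c_1$, and $\theta$ is injective on it. So $u'$ is a
finite system, and $u=Zu'$ for a matrix $Z$ as in
Lemma~\ref{lem:transformation}. We have $\delta(u')=0$ and
$\deg\det Z=-1$.

For $u'$ the numbers $e_--e_+$ lie between $-m$ and $n-1$. By
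\eqref{eq:ranges} and \eqref{eq:MV}, the map $\partial_{u'}$ is therefore
injective in degree $0$. As in the previous proof, $\res_{u'}$ generates the
dual of $(P/u'P)_0=\cO$, so it is a unit multiple of $\theta$. By
Lemma~\ref{lem:transformation}, the isomorphism \eqref{eq:Cdual} sends
$\det Z$ to a unit multiple of $\theta$. Now \eqref{eq:eta} gives
$e_\theta C=\varpi^{-\eta}\cO\det Z$. Applying $\theta$ and using
$\theta(C)=\varpi^\gamma\cO$, we find
$$
v(\theta(\det Z))=\eta+\gamma.
$$

The module $\ideal{p}/\ideal{p}^2$ has $s+1$ generators and $s$ relations,
given by the Jacobian matrix of $u$ at $\theta$. This matrix is $\theta(Z)$
times the Jacobian matrix of $u'$. The maximal minors of the latter generate
the ideal $(\theta(b_0),\theta(c_1))$, and the assertion follows.
\end{proof}

\section{Fontaine-Laffaille Modules}\label{sec:FL}

We write $G_l\supset I_l$ for decomposition and inertia groups at a prime
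$l$. The cyclotomic character $\eps$ has Hodge-Tate weight $1$ and reduction
$\bar\eps$. Fix an integer $k$ with $2\leq k\leq p-1$.

A finitely generated $\cO$-module with an action of $G_p$ will be called an
\emph{FL module} if it is a subquotient of a lattice in a crystalline
representation with Hodge-Tate weights in $[0,p-2]$. This class is closed
under finite sums and subquotients, and a lattice belongs to it if all its
finite quotients do. The theory of \cite{FL} gives an exact, fully faithful
functor $D$ from FL modules to filtered modules with divided Frobenius maps.
It is exact on each step of the filtration, and
$D(X)\otimes E=D_{\mathrm{cris}}(X\otimes E)$.

If $X$ and $Y$ are FL modules that are both free over $\cO$, or both free
over $\cO/\varpi^i$, then the extensions among FL modules over this ring are
computed by the exact sequence
\begin{multline}\label{eq:FLext}
0\To\Hom_{G_p}(X,Y)\To\Fil^0\Hom(D(X),D(Y))\\
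\xrightarrow{1-\varphi}\Hom(D(X),D(Y))\To\Ext^1_\FL(X,Y)\To0
\end{multline}
(see \cite{DFG}, \S2.1, and \cite{CHT}, \S2.4.1).

As usual, $\HF^1_f$ of a lattice, respectively of a divisible module, is the
preimage, respectively the image, of $\HF^1_f$ of the associated vector
space. For an FL lattice $\Lambda$ we have
$\Ext^1_\FL(\Lambda,\Lambda)=\HF^1_f(\Q_p,\End\Lambda)$. By
\eqref{eq:FLext} this group surjects onto
$\Ext^1_\FL(\Lambda/\varpi^i,\Lambda/\varpi^i)$. The direct limit of the
latter groups is therefore $\HF^1_f(\Q_p,\End\Lambda\otimes E/\cO)$.

\begin{lem}\label{lem:ordinary}
Let $X$ be an FL module such that $I_p$ acts on each simple subquotient
either trivially or by $\bar\eps^{k-1}$. There is a functorial exact
sequence
$$
0\To X^\mult\To X\To X^\unr\To0
$$
in which $I_p$ acts by $\eps^{k-1}$ on $X^\mult$ and trivially on $X^\unr$.
Moreover, $D(X^\mult)=D(X)/\Fil^0$ and $D(X^\unr)=\Fil^0D(X)$. These two
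modules become functorially isomorphic to $X^\mult$ and $X^\unr$ after
tensoring over $\Z_p$ with the Witt vectors of $\overline{\FF}_p$.
\end{lem}
\begin{proof}
By passing to the limit we may assume that $X$ is finite. Let $Y_1$ and
$Y_2$ be simple subquotients on which $I_p$ acts by $\bar\eps^{k-1}$,
respectively trivially. The filtrations of $D(Y_1)$ and $D(Y_2)$ jump only
at $1-k$, respectively $0$. An extension of $Y_1$ by $Y_2$ is killed by
$\varpi$, because $Y_1\not\cong Y_2$. In \eqref{eq:FLext} for $(Y_1,Y_2)$
the two middle terms are equal and the first term is zero, so the extension
splits. Hence $X$ has a composition series that begins with all factors of
the first kind. They form $X^\mult$. The remaining assertions hold because
the FL modules with a single jump, at $-i$, are the twists by $\eps^i$ of
the unramified modules.
\end{proof}

\section{The Tamagawa Number Formula}\label{sec:TNC}

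Let $f=\sum a_nq^n$ be a newform of weight $k$ and level $N$, where
$p\nmid Nk!$. We fix an isomorphism $\CC\cong\overline{\Q}_p$ that induces
the prime $\lambda$ of the coefficient field, and use it to extend $v$ to
$\CC$. Let $V=V_f$ be the representation over $E$ on which an arithmetic
Frobenius $\Frob_l$ has trace $a_l$. The $\lambda$-adic realisation of the
adjoint motive $A$ is the space $\ad^0V$ of endomorphisms of trace zero.

Let $\Sigma$ be a set of primes as in the introduction, and let $G$ be the
Galois group of the maximal extension of $\Q$ that is unramified outside
$\Sigma\cup\{p,\infty\}$. Then $\HF^1_\Sigma(X)$ denotes the group of
classes in $\HF^1(G,X)$ whose restriction to $G_p$ lies in
$\HF^1_f(\Q_p,X)$.

\begin{prop}\label{prop:vanishing}\
\begin{enumerate}
\item Let $h$ be a newform of weight $k$ whose level is supported on
$\Sigma$. Then $\HF^0(\Q_l,\ad^0V_h(1))=0$ for $l\in\Sigma$, and
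$\HF^1_\Sigma(\End V_h)=0$.
\item $\HF^1_\Sigma(E(\psi\eps^{1-k}))=0$ for each character $\psi$ of $G$
of finite order.
\end{enumerate}
\end{prop}
\begin{proof}
The first claim in (i) follows from local-global compatibility \cite{Ca} and
the genericity of the local components of $h$. It shows that
$\HF^1=\HF^1_f$ for $\ad^0V_h$ at each $l\in\Sigma$. By \cite{NT}, \S5, we
have $\HF^1_f(\Q,\ad^0V_h)=0$ unless $h$ has complex multiplication by a
subfield of $\Q(\mu_{p^\infty})$. This exception cannot occur in level prime
to $p$. Finally, $\HF^1_\Sigma(E)=0$ by class field theory.

In (ii), the local group $\HF^1$ vanishes at $l\in\Sigma$ and $\HF^1_f$
vanishes at $p$. By Poitou-Tate duality the Selmer group is dual to a
subspace of $\HF^2(G,E(\psi^{-1}\eps^k))$. As $k\geq2$, this space is zero
by a theorem of C.~Soul\'e \cite{So}.
\end{proof}

Since $A$ is critical, global duality shows that $\HF^1_f(\Q,\ad^0V(1))$
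vanishes as well.

Let $\Lambda\subset V$ be a stable lattice and $\cA=\ad^0\Lambda$. The trace
form identifies $\cA$ with $\cA^*$. For $j\in\{0,1\}$ we obtain the lattice
$\cA(j)^+$ of invariants under complex conjugation in the Betti realisation
of $A(j)$, and the lattice
$$
t(\cA(j))=\ad^0D(\Lambda)/\Fil^j
$$
in its tangent space. The comparison isomorphism identifies these two
modules after base change to $\CC$. Let $\Omega(\cA(j))$ be the determinant
of $\cA(j)^+\otimes\CC\To t(\cA(j))\otimes\CC$ with respect to $\cO$-bases.

For $l\neq p$ the Tamagawa exponent is
$$
\tam_l(\cA(j))=\len\HF^1(I_l,\cA(j))_\tors^{G_l}.
$$
At $p$ one uses the exact sequence
$$
0\To\HF^0\To D_{\mathrm{cris}}\To D_{\mathrm{cris}}\oplus t\To\HF^1_f\To0
$$
of \cite{BK} for $\ad^0V(j)$, where $t$ is the tangent space. It identifies
$\det t$ with $\det\HF^1_f\otimes\det^{-1}\HF^0$, and $\tam_p$ is defined by
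$$
{\det}_\cO\HF^1_f(\Q_p,\cA(j))\otimes{\det}^{-1}_\cO\HF^0(\Q_p,\cA(j))
=\varpi^{-\tam_p(\cA(j))}{\det}_\cO t(\cA(j)).
$$

The rationality part of the conjecture is known for $A$ and $A(1)$
(\cite{DFG}, \S2.3). The Tate-Shafarevich groups of $\cA$ and $\cA(1)$ are
dual to each other \cite{Fl}, and the first is $\HF^1_f(\Q,\cA\otimes E/\cO)$.
In the formulation of J.-M.~Fontaine and B.~Perrin-Riou (\cite{FP}; see also
\cite{DFG}, \S2.4), the $\lambda$-part of the conjecture for $L(A,j)$ is
therefore the equation
\begin{multline}\label{eq:TNC}
v\Big(\frac{L(A,j)}{\Omega(\cA(j))}\Big)=\len\HF^1_f(\Q,\cA\otimes E/\cO)
+\sum_l\tam_l(\cA(j))\\
-\len\HF^0(\Q,\cA\otimes E/\cO)-\len\HF^0(\Q,\cA(1)\otimes E/\cO),
\end{multline}
where $l$ runs through all primes. Its validity depends neither on $\Lambda$
nor on $E$ (loc.~cit.).

\begin{lem}\label{lem:tamagawa}
We have $\tam_l(\cA)=\tam_l(\cA(1))$ for all $l$, and $\tam_p(\cA)=0$.
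\end{lem}
\begin{proof}
For $l\neq p$ the finite $G_l$-modules $\HF^1(I_l,\cA)_\tors$ and
$\HF^1(I_l,\cA(1))_\tors$ are dual, so their invariants have the same
length.

The trace zero part of \eqref{eq:FLext} for $X=Y=\Lambda$ computes
$\HF^0(\Q_p,\cA)$ and $\HF^1_f(\Q_p,\cA)$ by the complex
$\Fil^0\ad^0D(\Lambda)\To\ad^0D(\Lambda)$. After tensoring with $E$ this is
a quasi-isomorphic subcomplex of
$D_{\mathrm{cris}}\To D_{\mathrm{cris}}\oplus t$, compatibly with the maps
to $\HF^1_f$ (compare \cite{BK}, Lemma~4.5). Hence $\tam_p(\cA)=0$.

The difference $\tam_p(\cA)-\tam_p(\cA^*(1))$ is the subject of the
conjecture $C_{EP}$ of \cite{FP}, which is proved for crystalline
representations of $G_p$ in \cite{BB}. It expresses the difference through
the valuations of the factors $\Gamma^*(i)$ at the Hodge-Tate weights and of
the determinant of the comparison isomorphism between $\cA$ and
$\ad^0D(\Lambda)$. The former are units because $p>k$. The latter is a unit
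because both lattices are self-dual under the trace form.
\end{proof}

We write $L^\Sigma$ for an $L$-function without its Euler factors $L_l$ at
$l\in\Sigma$.

\begin{prop}\label{prop:criterion}
For $j=1$, equation \eqref{eq:TNC} is equivalent to
$$
v\Big(\frac{L^\Sigma(A,1)}{\Omega(\cA(1))}\Big)
=\len\HF^1_\Sigma(\cA\otimes E/\cO)-\len\HF^0(\Q,\cA\otimes E/\cO).
$$
\end{prop}
\begin{proof}
Let ${}^\vee$ denote the Pontryagin dual. By Poitou-Tate duality the
sequence
\begin{multline*}
0\To\HF^1_f(\Q,\cA\otimes E/\cO)\To\HF^1_\Sigma(\cA\otimes E/\cO)\\
\To\bigoplus_{l\in\Sigma}\HF^1_f(\Q_l,\cA(1))^\vee\To\HF^1_f(\Q,\cA(1))^\vee
\end{multline*}
is exact. The groups $\HF^0$ and $\HF^1_f$ of $\ad^0V(1)$ vanish over $\Q$
and over $\Q_l$. So in both cases $\HF^1_f$ of $\cA(1)$ equals $\HF^0$ of
$\cA(1)\otimes E/\cO$. As $\Sigma$ is not empty, the last map is surjective.
The inflation-restriction sequence for $I_l$ gives
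$$
\len\HF^1_f(\Q_l,\cA(1))=\tam_l(\cA(1))-v(L_l(A,1)).
$$
The exponents $\tam_l$ with $l\notin\Sigma$ vanish, by
Lemma~\ref{lem:tamagawa} if $l=p$. The claim follows by adding lengths.
\end{proof}

\section{The Deformation Ring}\label{sec:def}

From now on $\lambda$ is an Eisenstein prime. The semisimplified reduction
of $V$ is $\bar\rho=\diag(\chi_1,\chi_2)$. The filtration of $D(\bar\rho)$
jumps at $1-k$ and $0$, so we can arrange that
$\chi_1|_{I_p}=\bar\eps^{k-1}$ and that $\chi_2$ is unramified at $p$. The
character $\chi=\chi_1\chi_2^{-1}$ is odd and nontrivial on $I_p$.

Choose $\sigma\in I_p$, of pro-order prime to $p$, such that
$\bar\eps(\sigma)$ generates $\FF_p^\times$. Then $\zeta=\eps(\sigma)^{k-1}$
is a root of unity and $\zeta-1$ is a unit.

\begin{defn}
Let $S$ be a complete noetherian local $\cO$-algebra with finite residue
field. A continuous lift $\rho:G\To\GL_2(S)$ of $\bar\rho$ is
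\emph{admissible} if $\rho(\sigma)=\diag(\zeta,1)$ and if $\rho$ defines an
FL module over each artinian quotient of $S$.
\end{defn}

These are closed conditions on the framed deformation ring. Hence there is a
universal admissible lift
$$
\rho=\begin{pmatrix}a&b\\c&d\end{pmatrix}:G\To\GL_2(\hR),
$$
whose formation commutes with finite extensions of $E$. By
Lemma~\ref{lem:ordinary},
\begin{equation}\label{eq:triangular}
c|_{G_p}=0,\qquad a|_{I_p}=\eps^{k-1},\qquad d|_{I_p}=1.
\end{equation}
For any representation that sends $\sigma$ to $\diag(\zeta,1)$ we have
\begin{equation}\label{eq:traces}
a(\tau)=\frac{\tr\rho(\sigma\tau)-\tr\rho(\tau)}{\zeta-1},\qquad
b(\tau)c(\tau')=a(\tau\tau')-a(\tau)a(\tau').
\end{equation}

\begin{lem}\label{lem:split}
Let $V'$ be a $p$-adic representation of $G$ with semisimplified reduction
$\bar\rho$ that is crystalline at $p$ with weights $0$ and $k-1$. Over a
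finite extension of its coefficient field, $V'$ comes from an admissible
lift.
\end{lem}
\begin{proof}
Choose a stable lattice and a basis of it in which $\sigma$ acts by
$\diag(\zeta,1)$. By \eqref{eq:traces} the diagonal entries reduce to
$\chi_1$ and $\chi_2$, and all products $b(\tau)c(\tau')$ reduce to zero. If
$b$ or $c$ does not reduce to zero, conjugate by $\diag(z^{\pm1},1)$, where
$z$ is a square root of a uniformiser.
\end{proof}

We need the following theorem of L.~Pan (\cite{Pa}, \S5.1), which builds on
\cite{SW2}.

\begin{thm}[Pan]\label{thm:Pan}
Let $\tilde\chi:G\To\cO^\times$ be an odd character that is de Rham at $p$
and whose reduction $\chi$ is nontrivial on $G_p$. Consider the universal
ring for the pseudo-representations of $G$ that lift $1+\chi$, have
determinant $\tilde\chi$ and restrict to a sum of two characters of $G_p$.
Regard it as an algebra over $\cO[\![1+p\Z_p]\!]$ by restricting the local
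character that lifts $1$ to inertia. Then this algebra is finite.
\end{thm}

\begin{prop}\label{prop:presentation}
There are integers $r,m\geq0$, $n\geq1$, a balanced finite system $u$ and an
isomorphism $\hR\cong\hP/u\hP$ with the following properties.
\begin{enumerate}
\item The entries $a(\tau)$, $b(\tau)$, $c(\tau)$, $d(\tau)$ lie in the
subring $\cR=P/uP$ and are homogeneous of degree $0$, $1$, $-1$, $0$.
\item The $\cO$-algebra $R=\cR_0$ is generated by the traces of $\rho$.
\item The $R$-modules $B=\cR_1$ and $C=\cR_{-1}$ are generated by the
$b(\tau)$, respectively the $c(\tau)$.
\end{enumerate}
\end{prop}
\begin{proof}
We first construct the grading. Let $S$ be any $\cO$-algebra killed by a
power of $\varpi$. Consider the representations $G\To\GL_2(S)$ with open
kernel that agree with $\bar\rho$ modulo nilpotent elements, send $\sigma$
to $\diag(\zeta,1)$ and make $S^2$ a union of FL modules. The entries of
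such a representation generate a finite local $\cO$-algebra with residue
field $\FF$. So these representations correspond to the homomorphisms
$\hR\To S$ with open kernel. They are permuted by conjugation with
$\diag(z,1)$, $z\in S^\times$. We obtain an action of $\mathbb{G}_m$ on the
formal spectrum of $\hR$ that fixes the closed point. It defines compatible
$\Z$-gradings on the quotients of $\hR$ by the powers of its maximal ideal,
and the entries have the degrees stated in (i).

Next we count generators. Write $W=\End\bar\rho=W_0\oplus W_1\oplus W_{-1}$
for the decomposition into the diagonal, upper right and lower left parts.
Let $\cL_j\subset\HF^1(\Q_p,W_j)$ be the space of FL extensions. By
\eqref{eq:FLext} its dimension is $2$, $1$, $0$ for $j=0,1,-1$. Let
$\HF^i_\cL(W_j)$ be the cohomology of $G$ with the condition $\cL_j$ at $p$
and no condition at $\Sigma$, defined by a mapping cone as in \cite{CHT},
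\S2.2. There is an exact sequence
\begin{multline*}
0\To\HF^1_\cL(W_j)\To\HF^1(G,W_j)\To\HF^1(\Q_p,W_j)/\cL_j\\
\To\HF^2_\cL(W_j)\To\HF^2(G,W_j)\To\HF^2(\Q_p,W_j)\To0.
\end{multline*}
Surjectivity on the right follows from the Poitou-Tate sequence, because
$\HF^0(G,W_j^\vee(1))$ injects into $\HF^0(\Q_l,W_j^\vee(1))$ for
$l\in\Sigma$. Each character in $W$ is trivial or odd. For such a character,
$\dim\HF^1-\dim\HF^2$ equals $1$ over $G$ and $1+\dim\HF^0$ over $\Q_p$.
Hence $\dim\HF^1_\cL(W_j)-\dim\HF^2_\cL(W_j)$ is $0$, $1$, $0$ for
$j=0,1,-1$, and we can define $r$, $m$, $n$ by the table
$$
\begin{array}{c|ccc}
 & W_0&W_1&W_{-1}\\ \hline
\dim\HF^1_\cL& r&m+1&n\\
\dim\HF^2_\cL& r&m&n
\end{array}
$$
The group generated by $\sigma$ has no higher cohomology on $W$, and
$W^\sigma=W^G$. So the tangent space of $\hR/\varpi$ is $\HF^1_\cL(W)$, with
its grading. We choose a basis of the cotangent space among the entries of
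$\rho(\tau)$, after subtracting the Teichm\"uller lifts of their residues.
This gives a surjection $\hP\To\hR$ that respects degrees. We have $n\geq1$,
since otherwise $c=0$, contrary to Lemma~\ref{lem:split} and the
irreducibility of $V$.

The kernel $J$ is closed and contains the homogeneous components of its
elements. The FL condition is liftable (\cite{CHT}, Lemma~2.4.1), and the
condition at $\sigma$ can always be restored by conjugation. The usual
obstruction argument (as in \cite{CHT}, Lemma~2.2.11) thus gives an
injection
$$
\Hom_\FF(J/\ideal{M}J,\FF)\To\HF^2_\cL(W).
$$
It is equivariant for conjugation by $\diag(z,1)$ with $z$ a Teichm\"uller
representative, and it commutes with unramified extensions of $E$. Taking
$z$ of large order, we see that the degree $j$ part of $J/\ideal{M}J$ has
dimension at most $\dim\HF^2_\cL(W_j)$, and vanishes for $|j|>1$. Adding
zeros if necessary, we find homogeneous generators $u$ of $J$, of which $r$,
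$m$ and $n$ have degree $0$, $1$ and $-1$. This proves (i) and (iii). By
\eqref{eq:traces}, the ring $R$ is topologically generated by traces.

It remains to show that $R$ is finite over $\cO$. The character
$\eps^{1-k}\det\rho$ is unramified at $p$. Its projection $\psi$ to the
principal units of $R$ therefore has finite order. Twist $\tr\rho$ by
$\psi^{-1/2}$ and by the Teichm\"uller lift of $\chi_2^{-1}$. By
\eqref{eq:triangular} the result is a pseudo-representation as in
Theorem~\ref{thm:Pan}, and its local character lifting $1$ is unramified. So
its values generate a finite $\cO$-algebra. Adjoining the values of $\psi$
gives a finite, hence closed, subalgebra that contains all traces. It
equals $R$.
\end{proof}

Let $\theta:\hR\To\cO$ be a local homomorphism of $\cO$-algebras with kernel
$\ideal{p}$, and let $\Lambda_\theta=\cO^2$ be the corresponding lift.

\begin{lem}\label{lem:tangent}
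For $X=E$ or $X=E/\cO$ there is a surjection
$$
\Hom_\cO(\ideal{p}/\ideal{p}^2,X)\To\HF^1_\Sigma(\End\Lambda_\theta\otimes X)
$$
whose kernel consists of the coboundaries of the diagonal matrices.
\end{lem}
\begin{proof}
By the universal property and the remarks after \eqref{eq:FLext}, the left
side is the group of cocycles that vanish at $\sigma$ and whose class lies
in $\HF^1_\Sigma$. Every class contains such a cocycle, because $\sigma$ has
pro-order prime to $p$. The coboundary of a matrix vanishes at $\sigma$
precisely if the matrix is diagonal.
\end{proof}

Note that $\Hom_\cO(\ideal{p}/\ideal{p}^2,E)$ is also the tangent space of
$\cR\otimes E$ at $\theta$, since both are the kernel of the Jacobian matrix
of $u$.

\section{The Hecke Algebra}\label{sec:Hecke}

Let $\cF$ be the set of newforms and primitive Eisenstein series of weight
$k$ whose level is supported on $\Sigma$ and whose semisimple residual
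representation is $\bar\rho$. For $k=2$ we count the non-holomorphic series
$E_2$ among the primitive Eisenstein series. For $h\in\cF$ let $N_h$ be the
level, $\delta_l(h)$ the degree of the Euler factor at $l$, and $h^\Sigma$
the form obtained by removing the Euler factors at $\Sigma$.

By \cite{Ca}, the exponent of $l\in\Sigma$ in
$$
N_\Sigma=N_h\prod_{l\in\Sigma}l^{\delta_l(h)}
$$
is $2$ plus the Swan conductor of $\bar\rho$ at $l$. So $N_\Sigma$ does not
depend on $h$, we have $N_\Sigma\geq9$, and $\cF$ is finite. We enlarge $E$
so that it contains the $4N_\Sigma$-th roots of unity and so that each
$h\in\cF$ comes from a point $\theta_h:\hR\To\cO$ (Lemma~\ref{lem:split}).
For an Eisenstein series we take the diagonal lift.

Consider the modular forms of weight $k$ on $\Gamma_1(N_\Sigma)$ with
Fourier coefficients in $\cO$, and the algebra generated by all Hecke and
diamond operators on them. The reduction of $g=f^\Sigma$ defines a maximal
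ideal $\ideal{m}$, which contains $U_l$ for $l\in\Sigma$. Let $\TT$, $\MF$
and $\CF$ be the localisations at $\ideal{m}$ of this algebra, of the
modular forms and of the cusp forms.

\begin{lem}\label{lem:basis}
The forms $h^\Sigma$ with $h\in\cF$ are a basis of $\MF\otimes E$. The ring
$\TT$ is reduced, and the first Fourier coefficient identifies $\MF$ with
$\TT^*$.
\end{lem}
\begin{proof}
Only the oldspaces of the $h\in\cF$ can contribute. On the factor at $l$ of
such an oldspace, $U_l$ has the simple eigenvalue $0$. Its other eigenvalues
are the inverse roots of the Euler polynomial, and these are units. So at
most the line of $h^\Sigma$ survives the localisation. For $h=E_2$ this line
is holomorphic, since $U_l$ multiplies the non-holomorphic term by $l$.

The line does survive. Indeed, let $\psi=\eps^{1-k}\det\rho$. The
eigenvalues on $h^\Sigma$ of $T_l$ and $\langle l\rangle$ for
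$l\notin\Sigma\cup\{p\}$, and of $T_p$, are the images under $\theta_h$ of
the elements
\begin{equation}\label{eq:eigenvalues}
\tr\rho(\Frob_l),\qquad\psi(\Frob_l),\qquad
d(\Frob_p)+p^{k-1}\psi(\Frob_p)d(\Frob_p)^{-1}
\end{equation}
of $R$. Their residues do not depend on $h$. This proves the first two
assertions. The operator $U_l$ preserves constant terms and is zero on
$\MF$. Hence all forms in $\MF$ have constant term zero, and the usual
duality applies.
\end{proof}

\begin{prop}\label{prop:RT}
The points $\theta_h$ induce an isomorphism $R\cong\TT$. Under it,
$T=R/\Ann_RC$ is the quotient acting faithfully on $\CF$, and $BC$ is the
ideal $I$ of operators that kill all Eisenstein series.
\end{prop}
\begin{proof}
Let $x:R\To\overline{\Q}_p$ be a homomorphism of $\cO$-algebras. If
$x(BC)=0$, we extend $x$ to $\cR$ by zero in all other degrees. Otherwise we
choose any extension; one exists because $R$ is a direct summand of the
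finitely generated $R$-algebra $\cR$. All $x(b_ic_j)$ have positive
valuation, so we can rescale by the grading until all $x(b_i)$ and $x(c_j)$
have positive valuation. In both cases $x$ extends to $\hR$ and defines an
admissible lift $\rho_x$. This lift is odd and crystalline at $p$.

If $x(BC)=0$, then \eqref{eq:triangular} shows that
$\rho_x=\psi_1\eps^{k-1}\oplus\psi_2$ with characters $\psi_i$ of finite
order that are unramified at $p$. So $\rho_x$ belongs to an Eisenstein
series in $\cF$. If $x(BC)\neq0$, then $\rho_x$ is irreducible. The main
theorem of \cite{SW2} states that an odd, irreducible, residually reducible
representation is modular, provided that its two residual characters differ
on $G_p$, that it has a rank one quotient over $I_p$ with trivial action,
and that its determinant is $\eps^{k-1}$ times a character of finite order,
with $k\geq2$. This applies to $\rho_x$. By \cite{Ca} and \cite{Sa} the
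level of the resulting newform is supported on $\Sigma$. As $R$ is generated
by traces, the points of $R\otimes E$ correspond bijectively to the elements
of $\cF$.

Let $R_h$ be the local ring of $R\otimes E$ at $\theta_h$. We claim that
$R_h=E$. Suppose first that $h$ is cuspidal. Then $BC$ generates the unit
ideal of $R_h$, so $\cR\otimes_RR_h$ is a ring of Laurent polynomials over
$R_h$ in one variable of degree $1$. By Lemma~\ref{lem:tangent} and
Proposition~\ref{prop:vanishing}.(i), its tangent space at $\theta_h$ has
dimension $1$. Hence $R_h=E$, and $C\otimes_RR_h$ has dimension $1$.

Suppose now that $h$ is an Eisenstein series. The cotangent space of
$\cR\otimes E$ at $\theta_h$ is graded. By Lemma~\ref{lem:tangent}, its
parts of degree $-1$ and $0$ are dual to
$\HF^1_\Sigma(E(\psi_2\psi_1^{-1}\eps^{1-k}))$ and $\HF^1_\Sigma(E)^2$. Both
vanish by Proposition~\ref{prop:vanishing}. The part of degree $-1$ is
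$C\otimes_{R,\theta_h}E$, so $C\otimes_RR_h=0$ by Nakayama's lemma. The part
of degree $0$ is then the cotangent space of $R_h$, and again $R_h=E$.

By Proposition~\ref{prop:duality}, $R$ is torsion-free. Thus $R$ and $\TT$
both embed into $\prod_{h\in\cF}\cO$. The images agree by
\eqref{eq:eigenvalues}, Proposition~\ref{prop:presentation}.(ii) and the
Chebotarev density theorem. The module $C$ is torsion-free as well, and
$C\otimes E$ is supported exactly at the cuspidal points. This identifies
$T$.

The ideals $BC$ and $I$ agree after inverting $p$. The ring $R/BC$
classifies the diagonal admissible lifts, that is, the pairs of characters
unramified at $p$ that lift $\chi_1\bar\eps^{1-k}$ and $\chi_2$. It is the
group ring over $\cO$ of a finite abelian $p$-group, hence torsion-free.
Therefore $BC=I$.
\end{proof}

In particular, $T$ is reduced and $\CF=T^*$. We put $\theta=\theta_f$ and
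define $\beta$, $\gamma$ and $\eta$ as in Section~\ref{sec:residues}. The
form $g\in\CF$ corresponds to $\theta\in T^*$, and $\eta$ is the number from
the introduction.

\begin{rem}
The dualising module $C$ of $T$ is minimally generated by $n$ elements. So
$T$ is Gorenstein if and only if $\dim\HF^1_\cL(W_{-1})=1$.
\end{rem}

\section{Cohomology of the Modular Curve}\label{sec:cohomology}

Let $Y$ be the curve over $\Z[1/N_\Sigma]$ that classifies elliptic curves
with an embedding of $\mu_{N_\Sigma}$. Let $\overline{Y}$ be its
compactification and $\omega$ the Hodge bundle. Write $\mathcal{W}$ for the
$(k-2)$-th symmetric power of the first cohomology of the universal curve,
with coefficients in $\cO$, and put
$$
\cH=\HF^1_{\textup{\'et}}(Y_{\overline{\Q}},\mathcal{W})(k-1)_{\ideal{m}}.
$$
Because $p\nmid N_\Sigma$ and $p>k$, the comparison theorem of G.~Faltings
applies (\cite{Fa}; see \cite{FJ}, \S1, and \cite{DFG}, \S1). It shows that
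$\cH$ is an FL module and that $D(\cH)$ is the corresponding logarithmic de
Rham cohomology. There are Hecke-equivariant identifications
\begin{equation}\label{eq:Hodge}
\Fil^0D(\cH)=\MF,\qquad
D(\cH)/\Fil^0=\HF^1(\overline{Y}_\cO,\omega^{2-k})_{\ideal{m}}.
\end{equation}
The Atkin-Lehner operator $w$ of level $N_\Sigma$ is an automorphism of the
cusp forms over $\cO$, and it interchanges the Hecke operators with their
adjoints. So Serre duality $\langle\ ,\ \rangle$ yields a perfect
Hecke-equivariant pairing
$$
\CF\times D(\cH)/\Fil^0\To\cO,\qquad[h,y]=\langle wh,y\rangle.
$$
It identifies $D(\cH)/\Fil^0$ with $\CF^*=T$. In particular, $\cH$ is
torsion-free.

Put $Q=T\otimes E$, which is a direct factor of $\TT\otimes E$, and let
$\cV$ be the corresponding summand of $\cH\otimes E$. The cuspidal points
$\theta_h$ define a map $\cR\To Q$ and a representation
$\rho_Q:G\To\GL_2(Q)$. The map is injective on $C$. In this section we
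regard $C$ as a submodule of $Q$, and $B$ acts through its image in $Q$. By
the Eichler-Shimura relation there is a $Q$-linear isomorphism
\begin{equation}\label{eq:ES}
\cV\cong Q^2
\end{equation}
under which $G$ acts by $\rho_Q\otimes\xi$. Here $\xi:G\To T^\times$ is a
power of the diamond character, so it is unramified at $p$. This twist
affects neither stable lattices nor adjoint representations.

The Eisenstein summand of $\cH\otimes E$ has the single weight $0$ by
\eqref{eq:Hodge}. So Lemma~\ref{lem:ordinary} applies to $\cH$. Being free
of rank $1$ over a local ring can be tested after a faithfully flat
extension. Applying this to $\cH^\mult$ and to the dual of $\cH^\unr$, we
get isomorphisms of $\TT$-modules
$$
\cH^\mult\cong T,\qquad\cH^\unr\cong\TT^*.
$$
The eigenspaces of $\sigma$ for $\zeta$ and $1$ split $\cH$ into these two
modules. We rescale \eqref{eq:ES} by an element of $Q^\times$ so that
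$\cH^\mult=T\oplus0$.

\begin{prop}\label{prop:lattice}
$\cH\cap\cV=T\oplus C$.
\end{prop}
\begin{proof}
Write $\cH\cap\cV=T\oplus H$, and let $T\oplus H'$ be the projection of
$\cH$ to $\cV$. The ideal $I$ is the intersection of $\TT$ with the factor
$Q$, and we view it as an ideal of $T$. The intersection of $\TT^*$ with the
cuspidal summand is $T^*$, and its projection to this summand is $I^*$.
Hence the inclusion $H\subset H'$ is isomorphic to $T^*\subset I^*$.

Both $T\oplus H$ and $T\oplus H'$ are stable under $G$. By
Proposition~\ref{prop:presentation}.(iii) this gives
$$
C\subset H,\qquad BH'\subset T.
$$
By \eqref{eq:Cdual} the modules $C$ and $H$ are isomorphic, so $C=xH$ for
some $x\in Q^\times$. As $xH\subset H$ and $\End_T(T^*)=T$, we have
$x\in T$. Proposition~\ref{prop:RT} now shows that
$$
IH'=CBH'\subset C=xH.
$$
In other words, $x^{-1}I\cdot I^*\subset T^*$. Thus every element of $I^*$
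is integral on $x^{-1}I$, which means that $x^{-1}I\subset I$. Since $I$ is
a faithful, finitely generated $T$-module, $x^{-1}$ is integral over $T$. So
$x$ is invertible in the normalisation of $T$. It lies in no maximal ideal
of $T$, and $C=H$.
\end{proof}

By means of the degeneracy maps, the $g$-eigenspace in the cohomology of $Y$
is a twist of the motive of $f$, compatibly with all comparison isomorphisms
(\cite{DFG}, \S1). We may therefore compute $A$ from it. We identify the
stable lattices of $V$ with those of $e_\theta\cV=E^2$, and we take $D$ with
respect to the latter. Then
$$
\Lambda_\theta=\cO\oplus\cO,\qquad\Lambda_0=\cO\oplus\varpi^\gamma\cO.
$$
Indeed, the reduction of a lattice has no quotient $\chi_2$ precisely if the
lattice is generated over $\cO[G]$ by its $\zeta$-eigenspace.

Let $\nu$ be the element of $e_\theta(D(\cH)/\Fil^0)\otimes E$ with
$[g,\nu]=1$. For a stable lattice $\Lambda$ we have
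$$
t(\ad^0\Lambda)=\Hom(\Fil^0D(\Lambda),D(\Lambda)/\Fil^0).
$$
Define the integer $i(\Lambda)$ by requiring that this module be generated
by the map $g\mapsto\varpi^{i(\Lambda)}\nu$.

\begin{cor}\label{cor:index}
$i(\Lambda_0)=\eta$ and $i(\Lambda_\theta)=\eta+\gamma$.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:lattice}, $\Lambda_0=e_\theta(\cH\cap\cV)$. The two
graded pieces of $D(\cH\cap\cV)$ are $\CF=T^*$ and $\CF^*=T$. The exactness
of $D$ and \eqref{eq:eta} give
$$
\Fil^0D(\Lambda_0)=e_\theta T^*=\varpi^{-\eta}\cO g,\qquad
D(\Lambda_0)/\Fil^0=e_\theta T=\cO\nu.
$$
For the second formula apply Lemma~\ref{lem:ordinary}, noting that
$\Lambda_\theta^\mult=\Lambda_0^\mult$ and
$\Lambda_\theta^\unr=\varpi^{-\gamma}\Lambda_0^\unr$.
\end{proof}

\section{Periods and $L$-Values}\label{sec:periods}

The calculations in this section follow \cite{Hi} and \cite{DFG}. We write
$x\sim y$ if $x,y\in\CC^\times$ have the same valuation. Let $\Lambda$ be
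any stable lattice and $\cA=\ad^0\Lambda$. Let $F_\infty$ be the
$\CC$-linear involution that complex conjugation induces on
$\Lambda\otimes\CC=D(\Lambda)\otimes\CC$.

\begin{lem}\label{lem:functional}
$L(A,0)/\Omega(\cA)\sim L(A,1)/\Omega(\cA(1))$. More precisely,
$$
\Omega(\cA(1))\sim\pi^2\Omega(\cA)\sim
\pi^2\varpi^{-i(\Lambda)}[g,F_\infty g],\qquad L(A,1)\sim\pi^2L(A,0).
$$
\end{lem}
\begin{proof}
Choose a basis $x_1,x_2$ of $D(\Lambda)$ with $x_1\in\Fil^0$. As $p$ is odd,
$F_\infty$ generates $\cA^+$. Hence
$$
\Omega(\cA)=\frac{x_1\wedge F_\infty x_1}{x_1\wedge x_2}
\sim\varpi^{-i(\Lambda)}[g,F_\infty g].
$$
Evaluation at $x_1$ identifies $t(\cA(1))$ with $D(\Lambda)$. Take a basis
of $\Lambda$ that diagonalises $F_\infty$, and let $e_{12}$ and $e_{21}$ be
the off-diagonal matrix units. Then $2\pi ie_{12}$ and $2\pi ie_{21}$ form a
basis of $\cA(1)^+$. In these coordinates one checks that
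$$
e_{12}x_1\wedge e_{21}x_1=-\tfrac12\,x_1\wedge F_\infty x_1,
$$
so that $\Omega(\cA(1))=2\pi^2\Omega(\cA)$.

By \cite{GJ}, the function
$\Gamma_{\mathbb{R}}(s+1)\Gamma_\CC(s+k-1)L(A,s)$ is invariant under
$s\mapsto1-s$, up to a sign and a power of the conductor. The conductor is
prime to $p$. Hence $L(A,0)\sim(k-1)(2\pi^2)^{-1}L(A,1)$.
\end{proof}

Let $\phi$ denote Euler's function.

\begin{prop}\label{prop:Lvalue}
$v\big(L^\Sigma(A,1)/\Omega(\cA(1))\big)=i(\Lambda)-v(\phi(N_\Sigma))$.
\end{prop}
\begin{proof}
For a form $h$ let $h^c$ be the form with complex conjugate coefficients.
Put $(h,h')=\int h\overline{h'}y^{k-2}\,dx\,dy$, where the integral is taken
over a fundamental domain of $\Gamma_1(N_\Sigma)$. The de Rham structure on
cusp forms is given by rational Fourier coefficients. So $F_\infty g$ is, up
to sign, the complex conjugate of the class of $g^c$. Computing the Serre
pairing by integration gives
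$$
[g,F_\infty g]\sim(4\pi)^{k-1}(wg,g^c).
$$

We claim that $a_1(wg)$ is a unit. The form $g$ is an integral linear
combination of the $f(tz)$ with $t\mid N_\Sigma/N$. The coefficient for
$t=N_\Sigma/N$ is a unit, being the product of the leading coefficients of
the Euler polynomials. Up to a unit, $w$ sends $f(tz)$ to
$\epsilon f^c(t'z)$, where $tt'=N_\Sigma/N$ and $\epsilon$ is the
pseudo-eigenvalue of $f$. Thus $\epsilon^{-1}wg$ is integral and its first
coefficient is a unit. As $w$ is an automorphism over $\cO$, the number
$\epsilon$ is a unit too. This proves the claim.

For $n$ prime to $N_\Sigma$ we have $a_n(wg)=\bar a_n\,a_1(wg)$, and for all
other $n$ we have $a_n(g^c)=0$. Consequently,
$$
\sum_n\frac{a_n(wg)\overline{a_n(g^c)}}{n^s}
=a_1(wg)\frac{\zeta^\Sigma(s-k+1)L^\Sigma(A,s-k+1)}{\zeta^\Sigma(2s-2k+2)},
$$
where $\zeta^\Sigma$ is the Riemann zeta function without the factors at
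$\Sigma$. By Rankin's formula (\cite{Sh}, \S2), the residue of the left side
at $s=k$ is $(4\pi)^k(wg,g^c)/(k-1)!$ divided by the hyperbolic volume
$$
\frac{\pi}{6}N_\Sigma^2\prod_{l\in\Sigma}(1-l^{-2})
=\pi^{-1}N_\Sigma^2\zeta^\Sigma(2)
$$
of the modular curve. The residue of $\zeta^\Sigma$ at $1$ is
$\phi(N_\Sigma)/N_\Sigma$. We obtain
$$
(wg,g^c)\sim\pi^{-k-1}\phi(N_\Sigma)L^\Sigma(A,1).
$$
By Lemma~\ref{lem:functional},
$\Omega(\cA(1))\sim\varpi^{-i(\Lambda)}\phi(N_\Sigma)L^\Sigma(A,1)$.
\end{proof}

\section{The Main Theorem}\label{sec:main}

It remains to compute the Selmer group and to compare the two sides.

\begin{thm}\label{thm:main}
Let $f$ be a newform of weight $k\geq2$ and level $N$. Let $\lambda$ be a
prime of its coefficient field that does not divide $Nk!$ and at which the
residual representation of $f$ is reducible. Then
\begin{enumerate}
\item the $\lambda$-part \eqref{eq:TNC} of the Tamagawa number conjecture
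holds for $L(A,0)$ and $L(A,1)$;
\item $\len\HF^1_\Sigma(\End\Lambda_0\otimes E/\cO)=\eta$ for every finite
set of primes $\Sigma$, with $p\notin\Sigma$, that contains the divisors of
$N$ and at least one odd prime.
\end{enumerate}
\end{thm}
\begin{proof}
Neither statement changes if we enlarge $E$, so we may use the notation of
the previous sections. By class field theory, $\HF^1_\Sigma(E/\cO)$ has
length $v(\phi(N_\Sigma))$. Hence, for every stable lattice $\Lambda$,
\begin{equation}\label{eq:scalars}
\len\HF^1_\Sigma(\End\Lambda\otimes E/\cO)
=\len\HF^1_\Sigma(\ad^0\Lambda\otimes E/\cO)+v(\phi(N_\Sigma)).
\end{equation}
We verify (i) for the lattice $\cA=\ad^0\Lambda_\theta$.

\begin{lem}\label{lem:Selmer}
We have
\begin{align*}
\len\HF^1_\Sigma(\End\Lambda_\theta\otimes E/\cO)
&=\eta+\gamma+\min(\beta,\gamma),\\
\len\HF^0(\Q,\cA\otimes E/\cO)&=\min(\beta,\gamma).
\end{align*}
\end{lem}
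\begin{proof}
The Selmer group is finite by Proposition~\ref{prop:vanishing}. By
Lemma~\ref{lem:tangent} it is the quotient of
$\Hom_\cO(\ideal{p}/\ideal{p}^2,E/\cO)$ by a divisible submodule. So it is
dual to the torsion submodule of $\ideal{p}/\ideal{p}^2$. The first formula
now follows from Proposition~\ref{prop:cotangent}, whose hypotheses hold by
Propositions~\ref{prop:presentation} and~\ref{prop:RT}.

An element of $\cA\otimes E/\cO$ that is fixed by $\sigma$ has the form
$\diag(z,-z)$. It is fixed by $G$ if and only if $z$ is killed by all
$\theta(b(\tau))$ and $\theta(c(\tau))$. These elements generate
$\varpi^{\min(\beta,\gamma)}\cO$.
\end{proof}

By the lemma and \eqref{eq:scalars}, the right side of the equation in
Proposition~\ref{prop:criterion} is
$$
\eta+\gamma-v(\phi(N_\Sigma)).
$$
By Proposition~\ref{prop:Lvalue} and Corollary~\ref{cor:index}, the left
side has the same value. This proves \eqref{eq:TNC} for $j=1$. By
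Lemmas~\ref{lem:tamagawa} and~\ref{lem:functional}, neither side of
\eqref{eq:TNC} depends on $j$. Thus (i) is proved.

As (i) does not depend on the lattice, the equation in
Proposition~\ref{prop:criterion} also holds for $\Lambda_0$. The reduction
of $\Lambda_0$ is a non-split extension of two distinct characters, so
$\HF^0(\Q,\ad^0\Lambda_0\otimes E/\cO)=0$. Using
Proposition~\ref{prop:Lvalue} and Corollary~\ref{cor:index} once more, we
get
$$
\len\HF^1_\Sigma(\ad^0\Lambda_0\otimes E/\cO)=\eta-v(\phi(N_\Sigma)).
$$
Together with \eqref{eq:scalars} this is (ii).
\end{proof}

\begin{cor}
Let $f$ be any newform of weight $k\geq2$ and level $N$. The $\lambda$-part
of the Tamagawa number conjecture for $L(A,0)$ and $L(A,1)$ holds for every
prime $\lambda$ that does not divide $N\,k!\,(2k-1)(2k-3)$.
\end{cor}
\begin{proof}
Let $\lambda\nmid Nk!$ be covered neither by Theorem~\ref{thm:main} nor by
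the theorem of \cite{DFG} recalled in the introduction. Then the residual
representation is absolutely irreducible and induced from the quadratic
subfield of $\Q(\mu_p)$. It is therefore isomorphic to its twist by
$\bar\eps^{(p-1)/2}$, so the quotient of its two inertial characters at $p$
has order $2$. By Fontaine-Laffaille theory this quotient is
$\bar\eps^{k-1}$ or $\bar\eps_2^{(p-1)(k-1)}$, where $\bar\eps_2$ is a
fundamental character of level $2$. In the first case $p=2k-1$, and in the
second $p=2k-3$.
\end{proof}

\end{document}
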